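\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\pf}{\medskip\noindent P r o o f. \ }
\newcommand{\epf}{\hfill\rule{0.5em}{0.5em}\medskip}
\newcommand{\sect}[1]{\bigskip\bigskip\centerline{\bf #1}\bigskip}
\begin{document}

\title{On the complete system of invariants of the Toda hierarchy\\ with bounded initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Toda hierarchy is considered on the set of all bounded doubly-infinite Jacobi matrices. The closure of every orbit is found: a matrix $J'$ is a coefficientwise limit of Toda evolutions of $J$ if and only if its spectrum is contained in that of $J$ and its reflection coefficient does not exceed that of $J$ in modulus. Thus the spectrum and the modulus of the reflection coefficient form a complete system of invariants, whatever the behaviour of the matrix at infinity and whatever its spectral type. All compact minimal sets are described. The same theorem is obtained for Darboux transformations of Schr\"odinger operators bounded below, which gives a precise form to McKean's conjecture on unimodular spectral classes.
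\end{abstract}

\sect{Introduction}

{\bf 1.} \ Let $\mathcal J$ be the set of Jacobi matrices
$$(J\omega)_k=b_{k-1}\omega_{k-1}+a_k\omega_k+b_k\omega_{k+1},\qquad k\in{\bf Z},\eqno(0.1)$$
with bounded $a_k\in{\bf R}$, $b_k>0$. The substitution $a_k=\dot x_k$, $b_k=\exp\frac{x_{k+1}-x_k}2$ turns the Toda lattice $\ddot x_k=e^{x_{k+1}-x_k}-e^{x_k-x_{k-1}}$ into the case $p(\lambda)=\lambda/2$ of the Toda hierarchy
$$\dot J=[\,p(J)_a,J\,].\eqno(0.2)$$
Here $p$ is a real polynomial, and $p(J)_a$ is the strictly upper triangular part of $p(J)$ minus the strictly lower one. These flows are global on $\mathcal J$ and commute [3], [9].

For rapidly stabilizing data, scattering theory describes the motion completely. The eigenvalues and the modulus of the reflection coefficient are conserved, and the flows move all the remaining data. Kudryavtsev [1], following Boutet de Monvel and Marchenko [2], constructed an analogue of the scattering data for non-stabilized matrices having an isolated interval of absolutely continuous spectrum of multiplicity two. By now the Cauchy problem has been solved in terms of the Weyl functions in very great generality [4], [5].

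A formula for the solution, however, does not tell us which spectral data are the actions and which are the angles. {\it In this paper we answer that question for all bounded data, by finding which matrices can be approached from a given one along the flows (0.2).}

\bigskip
{\bf 2. Notation.} \ Convergence in $\mathcal J$ means convergence of each coefficient. We denote by $X(J)$ the closure in $\mathcal J$ of the orbit of $J$ under all the flows (0.2). For a finite measure $\sigma$ we write $C\sigma(z)=\int(\lambda-z)^{-1}d\sigma(\lambda)$. The value of an analytic function at a real point is its limit from above, and $|B|$ is the Lebesgue measure of $B$.

Let $\nu_+$ be the spectral measure of the vector $b_0\delta_1$ for the part $k\ge1$ of $J$. Let $\nu_-$ be that of $b_{-1}\delta_{-1}$ for the part $k\le-1$. Put
$$m_\pm=C\nu_\pm,\qquad w_+=m_+,\qquad w_-=a_0-z-m_-,\qquad H=w_+-w_-.\eqno(0.3)$$
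The functions $w_\pm$ are the Weyl functions of $J$. The moduli of the reflection and transmission coefficients are defined for almost all real $\lambda$ by
$$r_J=\Bigl|\frac{\overline{w_+}-w_-}{w_+-w_-}\Bigr|,\qquad
T_J=\sqrt{1-r_J^2}=\frac{2\sqrt{\Im m_+\,\Im m_-}}{|H|}\eqno(0.4)$$
(see [8], [10]). For stabilized data these are the usual quantities.

\bigskip
{\bf 3.} \ Our result is the following.

\medskip
{\bf Theorem 4 (the main theorem).} {\it Let $J,J'\in\mathcal J$. Then $J'\in X(J)$ if and only if
$$\spec J'\subset\spec J\qquad\mbox{and}\qquad r_{J'}\le r_J\ \mbox{ almost everywhere}.\eqno(0.5)$$
In particular, $X(J)=X(J')$ if and only if $\spec J=\spec J'$ and $r_J=r_{J'}$ almost everywhere.}

\medskip
Consequently, every integral of the hierarchy that is semicontinuous on bounded subsets of $\mathcal J$ is a function of $\spec J$ and $r_J$.

Call a nonempty compact set $E\subset{\bf R}$ essentially closed if all its nonempty relatively open subsets have positive measure. Let $\mathcal R(E)$ be the set of matrices with $\spec J\subset E$ and $r_J=0$ almost everywhere on $E$. It is nonempty, compact and invariant [9], [15].

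\medskip
{\bf Corollary.} {\it For every essentially closed $E$, each orbit in $\mathcal R(E)$ is dense in $\mathcal R(E)$. The hierarchy has no other compact minimal sets in $\mathcal J$.}

\medskip
At the other extreme, let $b_k=1$ and let the $a_k$ be independent and uniformly distributed on $[-1,1]$. Almost surely the spectrum is $[-3,3]$ and is pure point, so that $r_J=1$. The orbit of this one matrix is therefore dense in the whole ball $\|J'\|\le3$.

\bigskip
{\bf 4.} \ The problem goes back to McKean [6]. He called two Schr\"odinger operators unimodularly equivalent if their $2\times2$ spectral measures satisfy $d\rho'=G\,d\rho\,G^{t}$ with $\det G(\lambda)=1$. He conjectured that such a class is what one obtains from any of its members by repeated Darboux transformations (``additions'') followed by a closure. The classical cases were examined in [6], [7].

The determinant of the density of $\rho$ equals $T^2/4\pi^2$. Hence Theorem 4 proves the discrete form of the conjecture in this sense: {\it unimodularly equivalent matrices always have the same orbit closure.} It also shows how the converse must be corrected, since the closure forgets the type of the singular spectrum. In section 6 we transfer the theorem to McKean's own setting.

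The necessity of (0.5) is due to Remling [8]; the invariance of $r_J$ is treated in [8], [9], [10]. The new assertion is the sufficiency. For reflectionless matrices, the hierarchy has been linearized on a compact group when $E$ is a finite-gap set [3] or a homogeneous set [11], [12]. That description is not available for general $E$, and all elements of $\mathcal R(E)$ may even fail to be almost periodic [13]. We know of no earlier description of the orbit closures for general $E$, or for matrices with singular continuous or dense point spectrum.

The theorem concerns the whole hierarchy and coefficientwise convergence. Nothing is asserted about the orbit of a single flow.

\bigskip
{\bf 5.} \ Let us describe the steps of the proof. As in [15], we parametrize a matrix by the function $\xi=\pi^{-1}\arg H$ and by the way in which the measure of $H$ is divided between $\nu_+$ and $\nu_-$.

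In section 2 we show that suitable factorizations $H=A_-H^*A_+$ produce elements of the closure of the orbit. This allows us to change the phase of the reflection coefficient arbitrarily. A factorization of the same function, made for another purpose, is the central step of [1].

In section 3 we use Darboux transformations at nonreal points to carry singular mass from $\nu_+$ to $\nu_-$ and back.

In section 4 we maximize $\int\varphi\xi$ over the orbit and prove that $\xi$ attains the pointwise bounds imposed by (0.5). The main difficulty is the part of the spectrum which has positive measure but carries no absolutely continuous component.

In section 5 we take weak limits of these extremal matrices to obtain any admissible modulus of the reflection coefficient. Then we adjust the phase and the singular mass.

\sect{1. The flows as transformations of a flag and auxiliary results}

{\bf 1.} \ A matrix $J\in\mathcal J$ is determined by its {\it triple} $(a_0,\nu_+,\nu_-)$. Every triple whose measures have compact infinite supports arises in this way. On bounded subsets of $\mathcal J$, convergence of matrices is the same as convergence of triples, the measures converging weakly. We shall also admit triples with finite or empty supports; (0.3) and (0.4) make sense for them. We write $\nu=\nu_++\nu_-$ and denote the singular part of a measure by the superscript $s$.

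Fix $J$. Let $K=\spec J$ and let $I=[E_-,E_+]$ be the convex hull of $K$. The function $-1/H$ is the Cauchy transform of the spectral measure of $\delta_0$, and
$$H(z)=z-a_0+C\nu(z)=(z-E_-)\exp\int_I\frac{\xi(\lambda)\,d\lambda}{\lambda-z},\qquad \xi=\frac1\pi\arg H\in[0,1].\eqno(1.1)$$
Thus convergence of $(a_0,\nu)$ is equivalent to weak convergence of $\xi$.

In a gap $(\alpha,\beta)$, that is, a component of $I\setminus K$, the function $H$ has no zeros and at most one pole. Hence $\xi=1_{(x,\beta)}$ there, for some $x\in[\alpha,\beta]$.

Put $f=\Im m_+/\Im H$, and $f=1/2$ where $\Im H=0$. Then
$$T=2\sqrt{f(1-f)}\,\sin\pi\xi.\eqno(1.2)$$
Let $\Sigma_j\subset K$, $j=0,1,2$, be the set where $m_\pm$ are finite and exactly $j$ of the numbers $\Im m_\pm$ are positive. The sets $\Sigma_1$, $\Sigma_2$ support the absolutely continuous spectrum of multiplicity one and two. So all three sets are unitary invariants up to sets of measure zero.

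We shall use Kolmogorov's inequality [19]
$$|\{\lambda:|C\sigma(\lambda)|>M\}|\le{\rm const}\,\|\sigma\|/M.\eqno(1.3)$$

\bigskip
{\bf 2.} \ Let $V_k$ be the closed span of $\delta_j$, $j\le k$. Call a Borel function $g>0$ on $K$ {\it admissible} if $\log g$ is bounded. Let $e_k$ be the normalized component of $g(J)\delta_k$ orthogonal to $g(J)V_{k-1}$. The $e_k$ form an orthonormal basis. Since $JV_k\subset V_{k+1}$, the matrix of $J$ in this basis belongs to $\mathcal J$. We denote it by $g\cdot J$.

Clearly $g\cdot(h\cdot J)=(gh)\cdot J$. Since $(g(J)V_k)^\perp=g(J)^{-1}V_k^\perp$, the reflections $k\mapsto-k$ and $k\mapsto1-k$ replace the action of $g$ by that of $1/g$. The first reflection interchanges $\nu_+$ and $\nu_-$. Part (a) of the next lemma is the well-known $QR$ solution of (0.2), see [14].

\medskip
{\bf Lemma 1.1.} {\it (a) The matrix $e^{tp}\cdot J$ solves (0.2). (b) $g\cdot J\in X(J)$ for all admissible $g$. (c) If $J_1\in X(J)$, then $X(J_1)\subset X(J)$.}

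\pf Let $J(t)$ solve (0.2) and let $\dot U=-Up(J(t))_a$, $U(0)=1$. Then $J(t)=U^*JU$. The operator $R=U^*e^{tp(J)}$ satisfies $\dot R=\bigl(p(J(t))_a+p(J(t))\bigr)R$, with an upper triangular coefficient. Hence $RV_k=V_k$ and $R$ has a positive diagonal. So $e_k=U\delta_k$, which proves (a).

If $P$ is the projection onto $V_k$, the projection onto $g(J)V_k$ is $g(J)P\,(Pg(J)^2P|_{V_k})^{-1}Pg(J)$. Thus the vectors $e_k$ depend continuously on $g(J)$ in the strong topology, as long as $\log g$ is uniformly bounded. Every bounded Borel function is a bounded limit of polynomials almost everywhere with respect to the spectral measure. This gives (b). The same observation shows that $J\mapsto e^p\cdot J$ is continuous on bounded sets, which gives (c).
\epf

We denote by $\mathcal O$ the set of all matrices $g\cdot J$, and by $Y$ the closure of the set of their triples. The set $Y$ is compact. A matrix lies in $X(J)$ exactly when its triple lies in $Y$.

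\bigskip
{\bf 3.} \ Let $\psi_\pm(k,z)$ be the solutions of $J\psi=z\psi$ that are square-summable at $\pm\infty$, with $\psi_\pm(0,z)=1$. Then $w_\pm=-b_0\psi_\pm(1,z)$. The resolvent has the entries $-\psi_-(j)\psi_+(k)/H$ for $j\le k$. Therefore, for real vectors $v^-\in V_0$ and $v^+\in V_{-1}^\perp$,
$$\bigl((J-z)^{-1}v^-,v^+\bigr)=-\frac{A_-(z)A_+(z)}{H(z)},\qquad A_\pm=\sum_kv^\pm_k\psi_\pm(k)=v_0^\pm+C(h_\pm\nu_\pm).\eqno(1.4)$$
Here $-h_\pm\in L^2(\nu_\pm)$ is the spectral image of the part $\pm k\ge1$ of $v^\pm$. Any real $h_\pm\in L^2(\nu_\pm)$ can occur.

Let $\rho$ be the $2\times2$ spectral measure of the vectors $\delta_0$, $-b_0\delta_1$. The spectral representation assigns to a real vector $v$ a function $\hat v=(d_v,c_v)\in L^2(\rho)$. For finitely supported $v$, these are the polynomials with $v=d_v(J)\delta_0-c_v(J)b_0\delta_1$. The absolutely continuous part of $\rho$ has rank two on $\Sigma_2$. All the rest of $\rho$ has rank one, because the singular spectrum is simple (Kac's theorem, see [16]).

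Put $\ell_\pm(v)=d_v+c_vw_\pm$. Then
$$A_\pm=\ell_\pm(v^\pm)\quad\mbox{almost everywhere on }\Sigma_2.\eqno(1.5)$$
Indeed, this is an identity for finitely supported vectors, and by (1.3) both sides are continuous in $v^\pm$ for convergence in measure.

At a point of $\Sigma_2$, the numbers $(\xi,f)$ determine the pair of points $w_+$, $\overline{w_-}$ of the upper half-plane up to maps $w\mapsto sw+t$, $s>0$, $t\in{\bf R}$. The number $T$ determines the hyperbolic distance between these points. Apply to $w_\pm$ an automorphism of the half-plane with denominator $d+cw$. The new value of $(\xi,f)$ depends only on the ratio $(d:c)$. We say that it is obtained by the {\it turn} $(d:c)$.

The automorphisms act transitively on pairs at a given distance, and freely if the distance is not zero. Hence, for $T<1$, the turns parametrize the level curve (1.2) homeomorphically. For $T=1$ this curve is a point.

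\medskip
{\bf Lemma 1.2.} {\it Almost everywhere on $\Sigma_2$, the data $(\xi,f)$ of $g\cdot J$ are obtained from those of $J$ by the turn $(d_{e_0}:c_{e_0})$. In particular, $T_{g\cdot J}=T_J$.}

\pf For $j\le0\le k$, apply (1.4) and (1.5) to $v^-=g(J)^{-1}e_j$ and $v^+=g(J)e_k$. The factors $g$ cancel, and the boundary value of $((J-z)^{-1}e_j,e_k)$ is $-\ell_-(e_j)\ell_+(e_k)/H$. The sequences $\ell_\pm(e_k)$ satisfy the difference equation of $g\cdot J$. Hence the Weyl solutions of $g\cdot J$ have the boundary values $\ell_\pm(e_k)/\ell_\pm(e_0)$.

Taking $k=1$, we see that both new Weyl functions arise from $w_\pm$ by one real fractional linear map with denominator $d_{e_0}+c_{e_0}w$. This map preserves the upper half-plane, since the new $w_+$ lies there.
\epf

From now on $T=T_J$. The next lemma is Remling's semicontinuity theorem [8]. We give a short proof which covers all triples.

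\medskip
{\bf Lemma 1.3.} {\it The transmission coefficient of any triple in $Y$ is at least $T$ almost everywhere.}

\pf Let the triples of $J_n\in\mathcal O$ converge to the given triple. For $t>0$ we have $T|H_n|\le t\Im m_{n,+}+t^{-1}\Im m_{n,-}$. By (1.1), $\log|H_n|\to\log|H|$ weakly in $L^2(I)$. The exponential is convex, so for compact $F\subset I$
$$\int_FT|H|\,d\lambda\le\liminf\int_FT|H_n|\,d\lambda\le\pi t\,\nu_+(F)+\pi t^{-1}\nu_-(F).$$
Taking sets with $\nu^s(F)=0$, we get $T|H|\le t\Im m_++t^{-1}\Im m_-$ almost everywhere. Now minimize over rational $t$.
\epf

\sect{2. Factorization and change of the phase}

{\bf Theorem 1 (factorization).} {\it Let $A_\pm=1+C(h_\pm\nu_\pm)$ with real $h_\pm\in L^2(\nu_\pm)$. Suppose that
$$H=A_-H^*A_+,\eqno(2.1)$$
where $H^*$ maps the upper half-plane into itself. Suppose also that for almost every $\lambda\in\Sigma_2$ there is a real vector $(d,c)\ne0$ such that both numbers $A_\pm/(d+cw_\pm)$ are positive.

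Then there is a sequence in $\mathcal O$ along which $\xi\to\pi^{-1}\arg H^*$ in measure. Along the same sequence, $(\xi,f)$ converges in measure on $\Sigma_2$ to the result of the turn $(d:c)$.}

\pf Let $v^\pm$ correspond to $A_\pm$ in (1.4). Their mixed spectral measure $\mu^*$ has the Cauchy transform $-1/H^*$. Hence it is positive, and its mass is $(v^-,v^+)=1$.

The vectors $\hat v^\pm(\lambda)$ are nonnegative multiples of one and the same vector. Where $\rho$ has rank one, this follows from $\mu^*\ge0$. On $\Sigma_2$ it follows from (1.5), which shows that both are positive multiples of $(d,c)$.

Let $|\cdot|$ be the pointwise norm defined by $d\rho/d\,{\rm tr}\,\rho$. Define $g_n^2$ as the ratio $|\hat v^+|/|\hat v^-|$ truncated to $[1/n,n]$, with $0/0=1$. The functions $g_n\hat v^-$ and $g_n^{-1}\hat v^+$ have the same pointwise limit, and their norms are at most $|\hat v^-|+|\hat v^+|$. So $g_n(J)v^-$ and $g_n(J)^{-1}v^+$ converge in norm to one vector $e$. Its spectral measure is $\mu^*$, and $\|e\|=1$.

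Let $e^n_k$ be the basis defined by $g_n$. The vector $g_n(J)v^-$ involves only the $e^n_k$ with $k\le0$, and $g_n(J)^{-1}v^+$ only those with $k\ge0$. It follows that $\pm e_0^n\to e$ for suitable signs.

The spectral measures of $e_0^n$ thus tend to $\mu^*$ in variation. By (1.3), $1/H_n\to1/H^*$ in measure, which gives the first assertion. On $\Sigma_2$ the direction of $\hat e^n_0$ tends to $(d:c)$ in measure, and Lemma 1.2 gives the second.
\epf

{\bf Lemma 2.1.} {\it Let $\xi^*$, $f^*$ be measurable functions with values in $[0,1]$. Suppose that they satisfy (1.2) on $\Sigma_2$, and that $\xi^*=\xi$ outside $\Sigma_1\cup\Sigma_2$. Then there is a sequence in $\mathcal O$ along which $\xi\to\xi^*$ in measure, and $f\to f^*$ in measure on $\Sigma_2$.}

\pf Call two points of a level curve neighbours if one is obtained from the other by a turn whose angles $\gamma_\pm=\arg(d+cw_\pm)$ satisfy $|\gamma_\pm|<\pi/5$. The angles add under composition of turns, and being neighbours is an open relation.

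Assume first that $(\xi^*,f^*)$ is a neighbour of $(\xi,f)$ on $\Sigma_2$ and that $|\xi^*-\xi|<1/5$ on $\Sigma_1$. On $\Sigma_2$ let $\gamma_\pm$ be the angles of the turn. At a point of $\Sigma_1$ with $\Im m_\pm>0$, put $\gamma_\pm=\pi(\xi-\xi^*)$ and $\gamma_\mp=0$. In both cases $\pi\xi^*=\pi\xi-\gamma_+-\gamma_-$.

Let $F$ be the part of $\Sigma_1\cup\Sigma_2$ where the nonzero values of $\Im m_\pm$ are at least $\delta$. After removing a null set we have $\nu^s(F)=0$. Put
$$A_\pm(z)=\exp\frac1\pi\int_F\frac{\gamma_\pm(\lambda)\,d\lambda}{\lambda-z}.$$
Since $|\arg A_\pm|\le\pi/5$, Smirnov's theorem [19] shows that $A_\pm-1$ belongs to the Hardy class $H^2$. Hence $A_\pm=1+C(h_\pm\nu_\pm)$, where $h_\pm=\Im A_\pm/\Im m_\pm$ on $F\cap\{\Im m_\pm>0\}$ and $h_\pm=0$ elsewhere. These functions lie in $L^2(\nu_\pm)$.

The function $H/(A_-A_+)$ has the form (1.1), with $\xi$ replaced by $\xi^*$ on $F$. So Theorem 1 applies. Letting $\delta\to0$, we obtain the lemma in this case.

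In the general case, the required turn is $(\cos s:\sin s)$ with a measurable $s=s(\lambda)\in[0,\pi)$. When the parameter runs from $0$ to $s$, the angle $\gamma_+$ increases and $\gamma_-$ decreases, each by less than $\pi$. Divide the variation of $\gamma_+-\gamma_-$ into twelve equal parts. This gives a chain of neighbours. On $\Sigma_1$ divide $\xi^*-\xi$ into twelve equal parts.

Now apply the special case twelve times, each time to the matrix obtained at the preceding step. By openness, its hypothesis holds outside a set of arbitrarily small measure. On that set we prescribe no change.
\epf

\sect{3. Darboux transformations and transfer of the singular spectrum}

{\bf 1.} \ Let $z_1=x+i\eta$ with $\eta>0$, and suppose that $w_+$ is not constant. Put $w_1=w_+(z_1)$, $u=\Re w_1$ and $\varepsilon=\eta/\Im w_1$. Define a fractional linear map $D$, depending on $z$, by
$$\frac{Dw-w_1}{Dw-\overline{w_1}}=\frac{z-\overline{z_1}}{z-z_1}\cdot\frac{w-w_1}{w-\overline{w_1}},\eqno(3.1)$$
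or, equivalently,
$$Dw=\frac{(z-x-\varepsilon u)w+\varepsilon|w_1|^2}{z-x-\varepsilon(w-u)}.\eqno(3.2)$$
On $w_+$ this is a step of the Schur--Nevanlinna algorithm. Formula (3.1) keeps its form under any change of the variable $w$ by an automorphism of the half-plane. Darboux transformations at nonreal points are also used in [4], to construct the flows.

Let $S$ be the shift $(a_k,b_k)\mapsto(a_{k+1},b_{k+1})$.

\medskip
{\bf Lemma 3.1.} {\it For $g=|\lambda-z_1|^{-1}$, the Weyl functions of $S(g\cdot J)$ are $(1+\varepsilon)Dw_\pm$.}

\pf The Weyl functions depend only on the operator $J$ and the subspace $V=V_0$. Namely, let $P$ be the projection onto $V$ and write $(1-P)JP=(\cdot,e)h$ with $\|e\|=1$. In terms of the compressions of $J$,
$$w_+=\bigl((J_{V^\perp}-z)^{-1}h,h\bigr),\qquad 1/w_-=\bigl((J_V-z)^{-1}e,e\bigr).\eqno(3.3)$$
We must compute (3.3) for the subspace $g(J)V_1$. We may use $V'=(J-\overline{z_1})^{-1}V_1$ instead, since the two differ by a unitary function of $J$.

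Identify $V_0^\perp$ with $L^2(\nu_+)$, so that $b_0\delta_1$ becomes the function $1$. Then $V'^\perp=(J-z_1)V_1^\perp$ is the orthogonal complement in $L^2(\nu_+)$ of the unit vector $\chi=\sqrt\varepsilon/(\lambda-\overline{z_1})$. Thus $V'=V_0\oplus{\bf C}\chi$.

Let $h_0$ be the projection of $1$ onto $V'^\perp$. The projections of $J\delta_0$ and $J\chi$ onto $V'^\perp$ are $h_0$ and $\sqrt\varepsilon\,h_0$. Hence
$$e=(\delta_0+\sqrt\varepsilon\,\chi)/\sqrt{1+\varepsilon},\qquad h=\sqrt{1+\varepsilon}\,h_0.$$
Let $R$ be multiplication by $(\lambda-z)^{-1}$. By the Schur complement formula, the new $w_+$ is $(1+\varepsilon)\{w_+-(R1,\chi)(R\chi,1)/(R\chi,\chi)\}$. Here
$$(R1,\chi)(R\chi,1)=\frac{\varepsilon(w_+-w_1)(w_+-\overline{w_1})}{(z-z_1)(z-\overline{z_1})},\qquad
(R\chi,\chi)=\frac{\varepsilon(w_+-u)-(z-x)}{(z-z_1)(z-\overline{z_1})},$$
and we obtain $(1+\varepsilon)Dw_+$.

The block of $(J_{V'}-z)^{-1}$ on the vectors $\delta_0$, $\chi$ is the inverse of
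$$\begin{pmatrix}w_-&\sqrt\varepsilon\,\overline{w_1}\\ \sqrt\varepsilon\,w_1&x+\varepsilon u-z\end{pmatrix}.$$
The quadratic form of this inverse at $(1,\sqrt\varepsilon)$ equals $1/Dw_-$.
\epf

Let $\mathcal W$ be the set of pairs $(\kappa w_+,\kappa w_-)$, where $\kappa>0$ and $w_\pm$ come from a triple in $Y$. Suppose that pairs from $\mathcal W$ converge on an open subset of the half-plane to finite limits that are not identically equal to each other. Then the limit pair lies in $\mathcal W$, because $Y$ is compact and $H$ has no zeros. We use this fact without further mention.

For the pair of a triple we have $1/\varepsilon=\Gamma(z_1)$, where
$$\Gamma(z)=\int\frac{d\nu_+(\lambda)}{|\lambda-z|^2}.$$
The function $\Gamma$ is unbounded in every half-disk centered at a point of ${\rm supp}\,\nu_+$. Otherwise $\Im m_+=O(\Im z)$ there, and $\nu_+$ would vanish near that point.

\medskip
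{\bf Lemma 3.2.} {\it If $(w_+,w_-)\in\mathcal W$ and $w_+$ is not constant, then $(Dw_+,Dw_-)\in\mathcal W$.}

\pf By continuity and Lemmas 1.1 and 3.1, it suffices to show that $SJ\in X(J)$ for every $J\in\mathcal J$.

The support of $\nu_+$ is infinite, so it meets open intervals $\Delta$ with arbitrarily small $\nu_+(\Delta)$. Let $z_1$ tend to a point of $\Delta\cap{\rm supp}\,\nu_+$ in such a way that $\varepsilon\to0$. The Cauchy inequality gives $|w_1|\le(\nu_+(\Delta)/\varepsilon)^{1/2}+O(1)$. So both $\varepsilon$ and $\varepsilon|w_1|^2$ can be made arbitrarily small.

Then (3.2) tends to the identity, that is, $S(g\cdot J)\to J$. Thus $S^{-1}J\in X(J)$. By reflection, $SJ\in X(J)$.
\epf

{\bf 2.} \ Let $(w_+,w_-)\in\mathcal W$. We use either the variable $W=w$, or the variable $W=1/(\theta-w)$ with a real $\theta\ne0$. In both cases $W_+={\rm const}+C\tau$, where $\tau$ is a positive measure with compact support. The replacement
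$$W_\pm\ \mapsto\ W_\pm-C\sigma,\qquad0\le\sigma\le\tau,\eqno(3.4)$$
will be called the {\it transfer} of $\sigma$. For $W=w$, it takes the triple $(a_0,\nu_+,\nu_-)$ to $(a_0,\nu_+-\sigma,\nu_-+\sigma)$.

\medskip
{\bf Theorem 2 (transfer).} {\it Let $\sigma\le\tau^s$, and suppose that $\sigma$ contains each atom of $\tau$ either entirely or not at all. Then the transfer of $\sigma$ gives a pair in $\mathcal W$.

In particular, together with any triple, $Y$ contains every triple that has the same $a_0$ and $\nu$, the same absolutely continuous parts of $\nu_\pm$, and no atoms common to $\nu_+$ and $\nu_-$.}

\pf We may subtract a real constant from $W$, so that $W_+=C\tau$, and assume $\tau^s\ne0$. For $y>0$ put
$$F_y(W)=\frac{iy-W}{iy+W},\qquad U_y(z)=-\frac y2\log|F_y(W_+(z))|.$$
As $y\to\infty$, we have $U_y\to\Im W_+$ in the half-plane and almost everywhere on ${\bf R}$. Writing $t=\Im W_+(\lambda)$, we also have
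$$0\le U_y(\lambda)\le\frac y2\log\frac{y+t}{|y-t|}.$$
The mean of the right-hand side over $y\in[N,2N]$ is at most ${\rm const}\cdot t$, uniformly in $N$. By dominated convergence, the mean of $\|U_y-\Im W_+\|_{L^1({\bf R})}$ over $[N,2N]$ tends to zero.

By Rudin's extension of Frostman's theorem [18], if $F$ is a nonconstant bounded analytic function, then $F-a$ has no singular inner factor for all $a$ outside a set of logarithmic capacity zero. Apply this to $F_1(W_+)$. It follows that for almost all $y$ the inner factor of $F_y(W_+)$ is a Blaschke product. We choose such $y\to\infty$ so that also $U_y\to\Im W_+$ in $L^1({\bf R})$.

Let $z_j=x_j+i\eta_j$ be the roots of $W_+(z)=iy$, counted with multiplicity. They lie within $\|\tau\|/y$ of ${\rm supp}\,\tau$. The canonical factorization gives
$$U_y(z)=\frac y2\sum_j\log\Bigl|\frac{z-\overline{z_j}}{z-z_j}\Bigr|+\frac1\pi\int\frac{\Im z}{|\lambda-z|^2}\,U_y(\lambda)\,d\lambda.$$
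The first term is $(1+o(1))\Im C\sigma_y(z)$, where $\sigma_y=y\sum\eta_j\delta_{x_j}$. The second tends to $\Im C(\tau-\tau^s)(z)$. Hence $\sigma_y\to\tau^s$ weakly.

Let $E$ be a finite union of intervals whose endpoints are not atoms of $\tau$. Select finitely many roots with $x_j\in E$, so that their part of $\sigma_y$ tends to $1_E\tau^s$. Let $B_y=\prod(z-z_j)/(z-\overline{z_j})$ over the selected roots. Then
$$\frac y{2i}\log B_y\to C(1_E\tau^s).$$

Apply Lemma 3.2 at these roots, one after another. By (3.1), each step divides both functions $F_y(W_\pm)$ by one factor of $B_y$. In particular, the value of $W_+$ at the next root is still $iy$. So $\mathcal W$ contains the pair defined by $F_y(W'_\pm)=F_y(W_\pm)/B_y$.

Since $F_y(W)=\exp(2i\arctan(W/y))$, we get $W'_\pm\to W_\pm-C(1_E\tau^s)$. Every $\sigma$ allowed in the theorem is a weak limit of measures $1_E\tau^s$. This proves the first assertion.

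For the second, apply the first to the reflected matrix to move all of $\nu_-^s$ to the right. Then move the required part back.
\epf{}{\bf 3.} \ We also need to divide an atom. Let $x$ be real with $\Gamma(x)<\infty$, and put $u=w_+(x)$. For $\varepsilon>0$ let $D_{x,\varepsilon}$ be the map (3.2) with $w_1=u$. It can be written as
$$\frac1{u-D_{x,\varepsilon}w}=\frac1{u-w}-\frac\varepsilon{x-z}.\eqno(3.5)$$
So it is the transfer of $\varepsilon\delta_x$ for $\theta=u$. The whole atom of $\tau$ at $x$ has mass $1/\Gamma(x)$. Conversely, at every atom $x$ of $\tau$ one has $\Gamma(x)<\infty$ and $w_+(x)=\theta$ (see [17]).

\medskip
{\bf Lemma 3.3.} {\it (a) For a matrix in $X(J)$, the pair $D_{x,\varepsilon}w_\pm$ lies in $\mathcal W$ if $\varepsilon=1/\Gamma(x)$. If $x\in{\rm supp}\,\nu_+$, the same holds for $0<\varepsilon<1/\Gamma(x)$.

(b) For a matrix in $\mathcal O$ and $\theta\ne0$, let $x$ be an atom of $\tau$ lying in the essential spectrum of $J$. Then the transfer of any part of this atom gives a pair in $\mathcal W$.}

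\pf (a) For the first claim let $z_1=x+i\eta$, $\eta\to0$, in Lemma 3.2. In the second case $\Gamma$ is unbounded near $x$ and tends to $\Gamma(x)$ along the vertical. So there are points $z_1\to x$ with $\Gamma(z_1)=1/\varepsilon$. For these points
$$|w_+(z_1)-u|\le|z_1-x|\,(\Gamma(x)/\varepsilon)^{1/2}\to0,$$
and $D\to D_{x,\varepsilon}$.

(b) Write $W_-=-C\tau_-$. The reflection $k\mapsto1-k$ replaces $w_\pm$ by $b_0^2/w_\mp$. If $\theta$ is replaced by $b_0^2/\theta$, it interchanges $\tau$ and $\tau_-$, up to a common constant factor. So (a) applies in both directions: an atom that is not isolated in the support of its measure may be transferred in part.

The point $x$ is an accumulation point of ${\rm supp}\,\tau$ or of ${\rm supp}\,\tau_-$. In the first case we are done. In the second, transfer the whole atom to $\tau_-$ and then return the required part. The supports stay infinite, so all the pairs involved come from matrices in $X(J)$.
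\epf

{\bf Lemma 3.4.} {\it Let $(\alpha,\beta)$ be a gap and $x'\in[\alpha,\beta]$. Take the function $\xi$ of a matrix in $\mathcal O$ and replace it on this gap by $1_{(x',\beta)}$. The result is the function $\xi$ of a triple in $Y$.}

\pf We may assume that $\alpha<x'<\beta$. Suppose first that $H$ has a pole $x$ in the gap, say an atom of $\nu_+$. Then apply Theorem 1 with $A_+=(z-x')/(z-x)$, $A_-=1$ and $(d,c)=(1,0)$.

Suppose that there is no pole. It is enough to find triples in $Y$ whose functions $H'$ tend to $H$ and have a pole in the gap. Indeed, by Hurwitz's theorem applied to $1/H'$, there are then such matrices in $\mathcal O$. We apply the first case to them and pass to the limit.

Let $H>0$ in the gap; for $H<0$ one argues in the same way at $\alpha$. The map $D_{x,\varepsilon}$ replaces $H$, up to the factor $1+\varepsilon$, by
$$H'=\frac{(z-x)^2H}{Z_+Z_-},\qquad Z_\pm(z)=z-x+\varepsilon(u-w_\pm(z)).$$
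We choose $x$ and $\varepsilon$ as follows.

If $\int(\lambda-\beta)^{-2}d\nu=\infty$, we may assume after a reflection that $\Gamma(\beta)=\infty$. Take $x\uparrow\beta$ and $\varepsilon=1/\Gamma(x)$. Then $\varepsilon\to0$ and $|\varepsilon u|\le(\varepsilon\|\nu_+\|)^{1/2}\to0$.

If the integral is finite, then $0<H(\beta)<\infty$. Also $\beta\in{\rm supp}\,\nu$, since otherwise the resolvent would be regular at $\beta$. We may assume that $\beta\in{\rm supp}\,\nu_+$, and we take $x=\beta$, $\varepsilon\to0$.

In both cases Lemma 3.3 (a) applies and $H'\to H$. The function $Z_-$ is eventually negative at the midpoint of the gap, while $Z_-(x-0)=\varepsilon H(x-0)>0$. So $H'$ has a pole in the gap.
\epf

\sect{4. Solution of the extremal problem}

Put $\vartheta=\pi^{-1}\arcsin T$. This function vanishes outside $\Sigma_2$. By (1.2) and Lemma 1.3,
$$\vartheta\le\xi\le1-\vartheta\eqno(4.1)$$
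for every triple in $Y$.

\medskip
{\bf Theorem 3.} {\it Let $\Xi\subset I$ be a finite union of intervals whose right endpoints belong to $K$. Let $\xi_\Xi=1-\vartheta$ on $\Xi$ and $\xi_\Xi=\vartheta$ on $I\setminus\Xi$. Then $Y$ contains a triple with $\xi=\xi_\Xi$.}

\pf Choose a polynomial $\varphi$ that, apart from its zeros, is positive on $\Xi$ and negative on $I\setminus\Xi$. Let $J_n\in\mathcal O$ be a maximizing sequence for the functional
$$\Phi=\int_I\varphi\,\xi\,d\lambda.$$
Then $\Phi(J_n)\to\max_Y\Phi$. By (4.1), $\varphi(\xi_\Xi-\xi_n)\ge0$. It suffices to show that the integral of this function tends to zero.

\smallskip
1. Apply Lemma 2.1 to $J_n$, with $\xi^*=\xi_\Xi$ on $\Sigma_1\cup\Sigma_2$ and $f^*=1/2$. It shows that the integral over $\Sigma_1\cup\Sigma_2$ is at most $\max_Y\Phi-\Phi(J_n)$.

On each gap $\xi_\Xi$ has the form $1_{(x',\beta)}$. So Lemma 3.4 gives the same bound for the integral over any one gap. By dominated convergence, the integral over $I\setminus K$ tends to zero.

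\smallskip
2. Suppose that the integral over $\Sigma_0$ does not tend to zero. Almost everywhere on $\Sigma_0$ the function $H_n$ is real, and $\xi_n\ne\xi_\Xi$ exactly where $\varphi H_n>0$. Apply (1.3) to $1/H_n$. We find $\kappa>0$ such that, along a subsequence,
$$|\{x\in\Sigma_0:\varphi(x)H_n(x)>\kappa\}|>\kappa.\eqno(4.2)$$
We shall increase $\Phi(J_n)$ by an amount independent of $n$, which is impossible. From here on the index $n$ is omitted.

Let $S_\pm$ be the polynomial part at infinity of $\varphi(z)\bigl(a_0-z\pm(m_+-m_-)\bigr)$. Put $q_\pm=2\varphi m_\pm-S_\pm$. Then
$$q_++q_-=2\varphi H.\eqno(4.3)$$
The reflection $k\mapsto-k$ interchanges $q_+$ and $q_-$ and preserves $\Phi$. So, by (4.2) and (4.3), we may assume that $q_+>\kappa$ on a part of $\Sigma_0$ of measure at least $\kappa/2$.

By (1.3), this part contains a Borel set $B$ with $|B|\ge\kappa/4$ on which $|w_+|<M$, where $M$ does not depend on $n$. After removing countably many points, $B$ lies in the essential spectrum.

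\smallskip
3. Let $\tau_\theta$ be the measure of $1/(\theta-w_+)$. We use the spectral averaging formula $\int\tau_\theta(B)\,d\theta=|B|$ (see [17]).

Since $w_+$ is real on $B$, the restriction of $\tau_\theta$ to $B$ is singular. It is carried by the points where $w_+=\theta$. Hence there is $\theta$ with $0<|\theta|<M$ and $\tau_\theta(B)\ge\kappa/8M$.

Let $0<s<\kappa/16M$. We claim that there is a measure $\sigma\le1_B\tau_\theta$ with $s\le\|\sigma\|\le2s$ whose transfer gives a pair in $\mathcal W$. If $B$ contains an atom of $\tau_\theta$ of mass at least $s$, use Lemma 3.3 (b). Otherwise, restrict $\tau_\theta$ to $B\cap(-\infty,t]$ with a suitable $t$, and use Theorem 2.

\smallskip
4. By (3.4), the transfer replaces $H$, up to a positive constant factor, by
$$H'=\frac H{\bigl(1-(\theta-w_+)C\sigma\bigr)\bigl(1-(\theta-w_-)C\sigma\bigr)}.$$
On the circle $|z|=\|J\|+1$ we have, uniformly in $n$,
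$$\log(H'/H)=(2\theta-w_+-w_-)\,C\sigma+O(s^2).$$
Moreover, $\varphi(w_++w_-)=S_++O(1/z)$ at infinity. Therefore, by (1.1), the increment of $\Phi$ equals
$$-\frac1{2\pi i}\oint\varphi\log\frac{H'}H\,dz=\int(2\theta\varphi-S_+)\,d\sigma+O(s^2).$$
Almost everywhere with respect to $\sigma$ we have $w_+=\theta$, so that the integrand is $q_+>\kappa$. The increment is thus at least $\kappa s-O(s^2)$. A fixed small $s$ gives the desired contradiction.
\epf

\sect{5. Proof of the main theorem}

{\bf Lemma 5.1.} {\it Let $\xi^*$ satisfy (4.1) on $I$ and have the form $1_{(x,\beta)}$ on every gap $(\alpha,\beta)$. Then $Y$ contains a triple with $\xi=\xi^*$ and $f=1/2$ almost everywhere.}

\pf Write $\xi^*=\vartheta+(1-2\vartheta)\omega$ with $0\le\omega\le1$. Divide $I$ by finitely many points of $K$ into intervals, each of which is either a gap or has length at most $1/n$. In each such interval $\Delta$, take the subinterval of length $\int_\Delta\omega$ adjacent to its right endpoint. Let $\Xi_n$ be the union of these subintervals. Then $1_{\Xi_n}\to\omega$ weakly, so $\xi_{\Xi_n}\to\xi^*$ weakly.

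Consider the triples given by Theorem 3 for the sets $\Xi_n$. For them $\sin\pi\xi=T$. By (1.2) and Lemma 1.3, $f=1/2$ on $\Sigma_2$. Outside $\Sigma_2$ their measures $\nu_n$ have no absolutely continuous part. So $\nu_{n,+}$ and $\nu_{n,-}$ have the same absolutely continuous part.

Passing to a subsequence, let $\nu_n^s\to\mu$. Let $E$ be a finite union of intervals whose endpoints are not atoms of $\mu$. By Theorem 2, we may assign the part of $\nu_n^s$ on $E$ to $\nu_{n,+}$ and the rest to $\nu_{n,-}$. In the limit we obtain a triple in $Y$ with
$$\xi=\xi^*,\qquad\nu_+-\nu_-=(2\cdot1_E-1)\mu.$$
Finally, let $1_E\to1/2$ weakly with respect to Lebesgue measure. For any limiting triple the difference $\nu_+-\nu_-$ is singular, so $f=1/2$.
\epf

\noindent P r o o f \ of Theorem 4. \ Let $J'\in X(J)$. Then $J'$ is a strong limit of operators unitarily equivalent to $J$, so $\spec J'\subset K$. Lemma 1.3 gives $r_{J'}\le r_J$.

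Conversely, assume (0.5). We mark the data of $J'$ by primes.

\smallskip
1. {\it We may assume that $\nu'_+$ and $\nu'_-$ have no common atoms.} A common atom gives an eigenvector $\omega$ of $J'$ with $\omega_0=0$. Under the flow (0.2) with $p=\lambda$, eigenvectors evolve by $\dot\omega=(J')_a\omega$. Whenever $\omega_0=0$, we thus have
$$\dot\omega_0=b'_0\omega_1-b'_{-1}\omega_{-1}=2b'_0\omega_1\ne0.$$
The eigenvalues are simple and countable, so common atoms occur only at countably many times. Condition (0.5) is preserved by the flow, and $X(J)$ is closed. This proves the claim.

\smallskip
2. {\it The set $Y$ contains a triple with $\xi=\xi'$ whose measures $\nu_\pm$ have the same absolutely continuous parts as $\nu'_\pm$.}

Since $\spec J'\subset K$, the function $\xi'$ has the form required in Lemma 5.1 on the gaps of $K$. If $|K|=0$, that lemma gives the claim at once.

Let $|K|>0$ and $0<\delta<1/2$. On $K$ put
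$$\xi_\delta=\delta+(1-2\delta)\xi',\qquad f_\delta=\delta+(1-2\delta)f',\qquad T_\delta=2\sqrt{f_\delta(1-f_\delta)}\,\sin\pi\xi_\delta.$$
Then $T_\delta>0$ and $T_\delta\ge T_{J'}\ge T$ on $K$.

Apply Lemma 5.1 with $\xi^*=\pi^{-1}\arcsin T_\delta$ on $K$ and $\xi^*=\xi'$ on the gaps. Both measures of the resulting triple have nonzero absolutely continuous parts. So it is the triple of a matrix $J_\delta\in X(J)$. By (1.2), the transmission coefficient of $J_\delta$ is $T_\delta$ on $K$ and zero elsewhere.

Apply Lemma 2.1 to $J_\delta$. It shows that the data $(\xi_\delta,f_\delta)$ on $K$, together with $\xi'$ on the gaps, are a limit in measure of the data of matrices in $X(J_\delta)\subset X(J)$. Letting $\delta\to0$, we find $J_n\in X(J)$ such that $\xi_n\to\xi'$ on $I$ and $f_n\to f'$ on $K$, in measure.

By (1.1), $\log(H_n/H')\to0$ in $L^2({\bf R})$. Hence $\Im m_{n,\pm}\to\Im m'_\pm$ in measure. Take a limit of the triples of $J_n$. It has $a_0=a_0'$ and $\nu=\nu'$. By Fatou's lemma, the densities of its measures $\nu_\pm$ are at least those of $\nu'_\pm$. The sums of the densities agree, so the densities are equal.

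\smallskip
3. By steps 1 and 2 and the second assertion of Theorem 2, the triple of $J'$ lies in $Y$. Thus $J'\in X(J)$. The last statement of the theorem follows from Lemma 1.1 (c).
\epf

\noindent P r o o f \ of the Corollary. \ Every matrix in $\mathcal R(E)$ has spectrum $E$ and transmission coefficient $1_E$. By Theorem 4, its orbit closure is $\mathcal R(E)$.

Conversely, let $J$ belong to a compact minimal set, which is then $X(J)$. Suppose that $|K|=0$. Theorem 3 with $\Xi=\emptyset$ gives a triple with $H=z-E_-$, that is, $\nu=0$. So $b_0$ is not bounded away from zero on the orbit, contrary to compactness in $\mathcal J$.

Hence $|K|>0$. Let $E$ be the support of the restriction of Lebesgue measure to $K$. It is essentially closed, and $\mathcal R(E)\subset X(J)$ by Theorem 4. By minimality the two sets coincide.
\epf

\sect{6. Additive classes of Schr\"odinger operators}

Let $Q=-d^2/dx^2+q$ be bounded below in $L^2({\bf R})$, with a real locally integrable $q$. Let $\psi_\pm(x,z)$ be its Weyl solutions and put $n_\pm=\psi'_\pm(0,z)/\psi_\pm(0,z)$. Define $r_Q$ by (0.4), with $n_\pm$ in place of $w_\pm$. McKean's {\it additions} are the transformations
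$$q\mapsto q-2\bigl(\log\psi_\pm(x,c_1)\bigr)'',\qquad c_1<\inf\spec Q.$$

To specify the closure, fix a number $c$ below the spectra under consideration. Write $\{u,v\}=uv'-u'v$. Normalize the positive solutions $\phi_\pm=\psi_\pm(\cdot,c)$ by $\{\phi_+,\phi_-\}=1$ and $\int_{-\infty}^0\phi_-^2=1$. The {\it normalized Weyl functions} are
$$w^Q_\pm=-\frac{\{\psi_\pm,\phi_+\}}{\{\psi_\pm,\phi_-\}}\bigg|_{x=0}.\eqno(6.1)$$
They differ from $n_\pm$ by one constant real fractional linear map.

\medskip
{\bf Theorem 5.} {\it The following conditions are equivalent:

(i) there are operators $Q_n$, each obtained from $Q$ by finitely many additions, such that $w^{Q_n}_\pm\to w^{Q'}_\pm$ locally uniformly in the upper half-plane;

(ii) $\spec Q'\subset\spec Q$ and $r_{Q'}\le r_Q$ almost everywhere.

If the potentials of $Q$ and $Q'$ belong to $L^2({\bf R})$, then the potentials of $Q_n$ converge to that of $Q'$ weakly in $L^2$. They converge in norm if equalities hold in (ii).}

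\pf 1. Put $B=-(Q-c)^{-1}$, $V=L^2({\bf R}_-)$ and $\zeta=-1/(z-c)$. The kernel of $B$ is $-\phi_-(x)\phi_+(y)$ for $x\le y$. So its off-diagonal block is $(\cdot,e)h$, with $e=\phi_-|_{{\bf R}_-}$ and $h=-\phi_+|_{{\bf R}_+}$.

Let $B_\pm$ be the compressions of $B$ to $L^2({\bf R}_\pm)$. From $\{\psi,\phi\}'=(z-c)\psi\phi$ we obtain, with the Wronskians taken at $0$,
$$(B_\pm-\zeta)\psi_\pm=\mp\zeta\{\psi_\pm,\phi_\mp\}\,\phi_\pm,\qquad
\int_{{\bf R}_\pm}\psi_\pm\phi_\pm=\pm\zeta\{\psi_\pm,\phi_\pm\}.$$
The functions $\psi_\pm(\cdot,z)$ span $L^2({\bf R}_\pm)$, so $h$ and $e$ are cyclic for $B_+$ and $B_-$. Hence $B$ is a matrix $J_Q\in\mathcal J$ in a basis for which $V_0=V$.

By (3.3) and the formulas above, the Weyl functions of $J_Q$ at $\zeta$ are $w^Q_\pm(z)$. So the convergence in (i) means $J_{Q_n}\to J_{Q'}$, and (ii) is condition (0.5) for $J_Q$, $J_{Q'}$.

An addition preserves the spectrum [20]. It acts on $n_\pm$ by $n\mapsto-u+(c_1-z)/(n-u)$ with a real constant $u$, so it preserves $r_Q$. Thus (i) implies (ii) by Theorem 4.

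\smallskip
2. Let $Q^0$ be obtained from $Q$ by the addition with $\psi_-(\cdot,c_1)$. Let $Q^1$ be obtained from $Q^0$ by the addition with its solution $\psi^0_+(\cdot,c_2)$. Put
$$L_1=\frac d{dx}+(\log\psi_-)',\qquad L_2=\frac d{dx}-(\log\psi_+^0)'.$$
These operators have bounded inverses, and [20]
$$L_1L_1^*=Q-c_1,\qquad L_j^*L_j=Q^0-c_j,\qquad L_2L_2^*=Q^1-c_2.$$
The nonzero solutions of $L_ju=0$ are not in $L^2({\bf R}_-)$. Hence $L_j^{-1}$ preserves $L^2({\bf R}_+)$.

The bounded invertible operator $Z=L_2L_1^{-1}$ therefore maps $L^2({\bf R}_+)$ onto itself. It intertwines $Q$ with $Q^1$, and $Z^*Z=(Q-c_2)(Q-c_1)^{-1}$. Its polar decomposition shows that
$$J_{Q^1}=g\cdot J_Q,\qquad g^2=\frac{\lambda-c_1}{\lambda-c_2},$$
where $\lambda=c-1/\zeta$ is the spectral variable of $Q$.

The closed additive group generated by these functions $\log g$ contains all real multiples of $(\lambda-c_1)^{-1}$; to see this, let $c_2\to c_1$. So it contains every continuous real function on $\spec Q$ that vanishes at infinity. Constant factors in $g$ have no effect. Hence the matrices obtained from $J_Q$ by additions are dense in $X(J_Q)$, and (ii) implies (i) by Theorem 4.

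\smallskip
3. Let $q\in L^2$. We recall that weak convergence of potentials in $L^2$ implies convergence of $n_\pm$.

Write $c_1=-\kappa^2$, $\kappa>0$, and $v=\kappa+(\log\psi_+)'$. Then $v'-2\kappa v+v^2=q$. The translates of $q$ tend weakly to zero, so $v\to0$ at $\pm\infty$. The equation then gives $v\in H^1$, and
$$\|q-2v'\|^2-\|q\|^2=-4\int v'(v^2-2\kappa v)=0.$$
The same holds for $\psi_-$. Thus additions preserve the $L^2$ norm.

Let $Q''$ correspond to a weak limit point of the potentials of $Q_n$. Then $w_\pm^{Q''}=w_\pm^{Q'}$. So the functions $n_\pm$ of $Q''$ and $Q'$ differ by a constant fractional linear map. Since $n_\pm=\mp\sqrt{-z}+o(1)$ as $z\to-\infty$, this map is the identity. By the Borg--Marchenko uniqueness theorem, $Q''=Q'$.

This proves the weak convergence. It also shows that the potential of $Q'$ has norm at most $\|q\|$. If equalities hold in (ii), we may interchange $Q$ and $Q'$. The two norms are then equal, and the convergence is strong.
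\epf

\sect{REFERENCES}

\begin{flushleft}
1. {\it M.~Kudryavtsev,} On an inverse problem for finite-difference operators of second order. arXiv preprint (October 2001).\\
2. {\it A.~Boutet de Monvel and V.~Marchenko,} The Cauchy problem for nonlinear Schr\"odinger equation with bounded initial data. Mat. Fiz. Anal. Geom. (1997), v.~4, p.~3--45.\\
3. {\it G.~Teschl,} Jacobi operators and completely integrable nonlinear lattices. Math. Surveys and Monographs, v.~72 (2000).\\
4. {\it S.~Kotani, J.~Xu and S.~Zhang,} Toda flow with unbounded initial data. arXiv:2604.05434.\\
5. {\it S.~Zhang,} Global well-posedness of the Toda lattice on an exact spectral phase space. arXiv:2607.11491.\\
6. {\it H.P.~McKean,} Geometry of KdV (1): Addition and the unimodular spectral classes. Rev. Mat. Iberoamericana (1986), v.~2, p.~235--261.\\
7. {\it N.~Ercolani and H.P.~McKean,} Geometry of KdV (4): Abel sums, Jacobi variety, and theta function in the scattering case. Invent. Math. (1990), v.~99, p.~483--544.\\
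8. {\it C.~Remling,} Generalized reflection coefficients. Comm. Math. Phys. (2015), v.~337, p.~1011--1026.\\
9. {\it C.~Remling,} Toda maps, cocycles, and canonical systems. arXiv:1712.00503.\\
10. {\it A.~Rybkin,} On the evolution of a reflection coefficient under the Korteweg--de Vries flow. J. Math. Phys. (2008), v.~49.\\
11. {\it M.~Sodin and P.~Yuditskii,} Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions. J. Geom. Anal. (1997), v.~7, p.~387--435.\\
12. {\it V.~Vinnikov and P.~Yuditskii,} Functional models for almost periodic Jacobi matrices and the Toda hierarchy. Mat. Fiz. Anal. Geom. (2002), v.~9, p.~206--219.\\
13. {\it A.~Volberg and P.~Yuditskii,} Kotani--Last problem and Hardy spaces on surfaces of Widom type. Invent. Math. (2014), v.~197, p.~683--740.\\
14. {\it P.~Deift, L.C.~Li and C.~Tomei,} Toda flows with infinitely many variables. J. Funct. Anal. (1985), v.~64, p.~358--402.\\
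15. {\it A.~Poltoratski and C.~Remling,} Reflectionless Herglotz functions and Jacobi matrices. Comm. Math. Phys. (2009), v.~288, p.~1007--1021.\\
16. {\it B.~Simon,} On a theorem of Kac and Gilbert. J. Funct. Anal. (2005), v.~223, p.~109--115.\\
17. {\it B.~Simon and T.~Wolff,} Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. Comm. Pure Appl. Math. (1986), v.~39, p.~75--90.\\
18. {\it W.~Rudin,} A generalization of a theorem of Frostman. Math. Scand. (1967), v.~21, p.~136--143.\\
19. {\it J.~Garnett,} Bounded analytic functions. Academic Press, New York (1981).\\
20. {\it P.~Deift,} Applications of a commutation formula. Duke Math. J. (1978), v.~45, p.~267--310.
\end{flushleft}

\end{document}
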